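\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\ge{\geqslant}\def\le{\leqslant}
\def\a{\alpha}\def\g{\gamma}\def\d{\delta}\def\D{\Delta}
\def\s{\sigma}\def\k{\kappa}\def\l{\lambda}\def\o{\omega}
\def\i{^{-1}}\def\<{\langle}\def\>{\rangle}
\newcommand{\BG}{\mathbb G}\newcommand{\BK}{\mathbb K}
\newcommand{\BZ}{\mathbb Z}\newcommand{\BQ}{\mathbb Q}
\newcommand{\bG}{\breve G}\newcommand{\bK}{\breve K}
\newcommand{\bF}{\breve F}\newcommand{\bO}{\breve{\mathcal O}}
\newcommand{\CA}{\mathcal A}\newcommand{\tW}{\tilde W}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\slo}{sl}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
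\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Affine Deligne-Lusztig varieties of arbitrary level]{Dimensions of affine Deligne-Lusztig varieties of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Affine Deligne-Lusztig varieties, Newton strata, contact loci}
\subjclass[2020]{14L05, 20G25}

\begin{abstract}
Let $H$ be an open subgroup of level $n$ in a parahoric subgroup of an unramified group. We show that the nonemptiness of the affine Deligne-Lusztig variety $X^H_y(b)$, and its dimension up to an explicit term, depend on the Hodge point of $y$ and the Newton point of $b$ only through finitely many linear forms, truncated at a constant multiple of $n$. For most $y$, we deduce a nonemptiness criterion and a dimension formula that hold for every $b$ and at every level. They are stated in terms of orders of contact with the Schubert divisors of the finite flag variety.
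\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $\BG$ be a reductive group over the ring of integers of a non-archimedean local field $F$. Let $\bF$ be the completed maximal unramified extension of $F$, with Frobenius $\s$, and let $\bG=\BG(\bF)$. For a $\s$-stable open subgroup $H$ of a parahoric subgroup and $y,b\in\bG$, set
$$X^H_y(b)=\{gH\in\bG/H;\ g\i b\s(g)\in HyH\}.$$
For hyperspecial and Iwahori subgroups, these are the usual affine Deligne-Lusztig varieties. For the $n$-th congruence subgroup, the double coset $HyH$ defines an $F$-crystal, or a local shtuka, truncated at level $n$. The nonemptiness of $X^H_y(b)$ then says that this truncation has a lift in the isogeny class $[b]$, and the dimension measures how many such lifts there are.

We study nonemptiness and dimension for all $H$ at once. Below the Iwahori level, the double cosets move in continuous families. So one cannot expect an answer in terms of the Iwahori-Weyl group alone.

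\subsection{The main result}
In this introduction, $\BG$ is split, almost simple and simply connected, and $\bK_n\subset H\subset\bK$. Here $\bK$ is the standard hyperspecial subgroup and $\bK_n$ is its $n$-th congruence subgroup. Write $y=k_1t^\l k_2$ with $k_1,k_2\in\bK$ and $\l$ dominant. Let $\nu_b$ be the Newton point of $b$. To each simple root $\a$, with fundamental weight $\o_\a$, we attach the \emph{gap} $\<\l,\a\>$ and the \emph{distance} $\<\l-\nu_b,\o_\a\>$. Set $\ell_H(y)=\dim HyH/H$ and
\begin{equation}\label{expected}
d^H_y(b)=\ell_H(y)-\<\l+\nu_b,\rho\>-\tfrac12\df(b).
\end{equation}
Let $f_\a$ be the generalized principal minor, given on the big cell $UTU^-$ by $f_\a(u\tau u')=\o_\a(\tau)\i$. It cuts out a Schubert divisor. We put $\dim\emptyset=-\infty$ and $\codim\emptyset=\infty$.

\begin{theorem}\label{intro}
There is a constant $c$, depending only on $\BG$, with the following properties.

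(1) For fixed $H,k_1,k_2$, the number $\dim X^H_y(b)-d^H_y(b)$ depends only on the truncated gaps and distances
$$\min\{\<\l,\a\>,cn\},\qquad\min\{\<\l-\nu_b,\o_\a\>,cn\}.$$
In particular, these decide whether $X^H_y(b)$ is empty.

(2) If all the gaps are at least $cn$, then for every $b$,
$$\dim X^H_y(b)=\ell_H(y)-\<\nu_b,2\rho\>-\codim_H Z,$$
where $Z=\{h\in H;\ \val f_\a(\s\i(k_2)hk_1)=\lceil\<\l-\nu_b,\o_\a\>\rceil\text{ for all }\a\}$. In particular, $X^H_y(b)\neq\emptyset$ if and only if $Z\ne\emptyset$.
\end{theorem}

Part (1) makes no assumption on $y$ or $b$. In part (2), the conditions on $h$ do not involve the Frobenius, and $b$ may be anywhere between the basic class and $[t^\l]$.

The statement for all unramified groups and all parahoric subgroups is Theorem \ref{main}. It has a third part, a nonemptiness criterion for large distances and arbitrary gaps. It follows that, for fixed $H$ and $b$ and for all $y$ outside a bounded set, the nonemptiness and the dimension of $X^H_y(b)$ are determined by the basic case (Corollary \ref{ghkr}). The linear growth of the bound $cn$ is optimal, see \S\ref{example}.

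\subsection{Some previous results}
For $H=\bK$, a nonempty $X^H_y(b)$ has dimension $d^H_y(b)$ by \cite{GHKR1} and \cite{Vi06}.

For Iwahori subgroups and basic $b$, nonemptiness was settled in \cite{GHN}, and the dimension in the shrunken Weyl chambers in \cite{He14}. G\"ortz, Haines, Kottwitz and Reuman \cite[Conjecture 9.5.1 (b)]{GHKR2} predicted that any fixed $b$ is governed by the basic class once the Iwahori-Weyl group element is long enough. He \cite{He21}, whose paper is our starting point, obtained the nonemptiness criterion and the dimension formula in the shrunken Weyl chambers when $\l\ge\nu_b+2\rho^\vee$. Related results are in \cite{MST}. The opposite range, where the gaps are large compared with the distances, is treated by Schremmer \cite{Sc}; see also \cite{Sa}. The prediction of \cite{GHKR2} is the Iwahori case of Corollary \ref{ghkr}.

Varieties of deeper level were introduced by Ivanov \cite{Iv}. They have been studied for particular $y$ and $b$ in connection with the local Langlands correspondence, see for instance \cite{CI}. We know of no earlier general nonemptiness criterion or dimension formula for them, even for $b=1$.

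\subsection{Old strategies}
At the Iwahori level, the main tool is the Deligne-Lusztig reduction, which proceeds one simple reflection at a time. In \cite{He21}, a lower bound on the dimension is obtained by reducing to the elements $xt^\l$ with $x$ in the finite Weyl group. These are cordial in the sense of Mili\'cevi\'c and Viehmann \cite{MV}. The lower bound is then matched with the virtual dimension. At deeper level there are no simple reflections to use, and no sharp upper bound is available.

\subsection{New strategy}
We compare $y$ with a nearby $\bF$-point on the boundary of the wonderful compactification. We work with matrices, so the compactification itself is never needed. Such a point lies in one of Lusztig's stable pieces \cite{Lu}. In section \ref{slices}, we reduce the study of Newton strata in a small ball to a transversal slice. In section \ref{models}, we treat a family of model slices, which take over the role of the elements $xt^\l$. Their union over all $\l$ is an open part of a cone, and purity forces the normalized codimension of the Newton strata to stabilize. In section \ref{reduction}, we squeeze an arbitrary small slice between two conjugates of model slices, for which the answers agree.

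The combination of purity with an upper bound on dimensions is due to Viehmann \cite{Vi13}, see also \cite{MV}. A link between Iwahori level varieties and the wonderful compactification over the residue field was found by He \cite{He11}. Newton strata in the slices attached to Coxeter elements were studied by Nie \cite{Ni}.

\section{Preliminary}

\subsection{The group}
Let $t$ be a uniformizer of $F$, $q$ the size of its residue field, and $\bO$ the valuation ring of $\bF$, with residue field $k$. Let $\BG$ be a connected reductive group over $\mathcal O_F$, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Let $\bK=\BG(\bO)$, let $\bK_n$ be the kernel of reduction modulo $t^n$, and let $\breve I\subset\bK$ be the standard Iwahori subgroup. We write $X_*$, $\Phi$, $\D$, $W_0$, $\tW$ for the coweight lattice, the roots, the simple roots, the Weyl group and the Iwahori-Weyl group, all over $\bF$. Let $N_T$ be the normalizer of $T$. Unless another ring is specified, subgroups of $\BG$ stand for their $\bF$-points.

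For $J\subset\D$, we have $\Phi_J$, $W_J$ and the parabolic subgroups $P_J=M_JU_J$ and $P_J^-=M_JU_J^-$. Let $\Lambda_J\subset X_*$ be the orthogonal complement of $J$. We fix $\xi_J\in\Lambda_J$ that is positive on $\D\setminus J$, and $\s$-invariant if $\s(J)=J$.

The valuation of a matrix is the least valuation of its entries. Fix a closed embedding of $\BG$ in a general linear group over $\mathcal O_F$. The \emph{size} of $g\in\bG$, and of $g\s$, is $|g|=-\min\{\val g,\val g\i\}$. It is subadditive, it vanishes on $\bK$, and $g\bK_{r+2|g|}g\i\subset\bK_r$. Up to constant factors, it is the distance by which $g$ moves the origin of the extended building.

For a $\s$-orbit $o\subset\D$, let $\o_o\in\BQ\Phi$ be the sum of the corresponding fundamental weights.

\begin{lemma}\label{comb}
Let $\d\in W_0\s$ and $J\subset\D$.

(1) If $\d(J)=J$ and $\o_o-\d\o_o\in\BQ J$, then $\d\o_o=\o_o$.

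(2) If $\d(J)\subset\Phi^+$, then $\bigcap_j\d^j\Phi_J=\Phi_{J'}$ for a $\d$-stable subset $J'\subset J$. There is $\zeta\in\Lambda_{J'}$, positive on $\D\setminus J'$, such that $\d\i\zeta-\zeta$ is positive on $J\setminus J'$.
\end{lemma}

\begin{proof}
(1) We have $\beta=\o_o-\d\o_o\in\BQ_{\ge0}J$. For an invariant inner product, $(\o_o,\beta)$ and $(\d\o_o,\beta)$ are nonnegative with sum zero. So both vanish and $(\beta,\beta)=0$.

(2) Let $m$ be the order of $\d$ on $X_*$. Set $\zeta=\sum_{j=0}^{m-1}\epsilon^j\d^{-j}\xi_J$ for a small rational $\epsilon>0$. If $\a>0$, then the first root $\d^j\a$ outside $\Phi_J$, if there is one, is positive. So $\zeta$ is dominant and vanishes exactly on $\bigcap_j\d^j\Phi_J$. This set is therefore of the form $\Phi_{J'}$, and $\d$ preserves its positive roots. On $J$ we have $\d\i\zeta=\epsilon\i\zeta$. Finally, replace $\zeta$ by a multiple in $X_*$.
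\end{proof}

\subsection{The $\s$-conjugacy classes}\label{BG}
We regard $\s$-conjugation as conjugation of $\bG$ on the coset $\bG\s$. A class $[b]$ is determined by its Kottwitz invariant $\k(b)$ and its dominant Newton point $\nu_b$ \cite{Ko85}. Let $\mathbb J_b$ be its $\s$-centralizer and $\df(b)=\operatorname{rank}_F\BG-\operatorname{rank}_F\mathbb J_b$. An orbit $o$ is a \emph{break} of $b$ if $\nu_b$ is positive on $o$. For $\l\in X_*$, set
$$d_o(\l,b)=\<\l-\nu_b,\o_o\>,\qquad\len(\l,b)=\<\l-\nu_b,\rho\>+\tfrac12\df(b).$$
The \emph{gaps} of the pair $(\l,b)$ are the $\<\l,\a\>$ with $\a\in\D$, and its \emph{distances} are the $d_o(\l,b)$. Two pairs with dominant coweights are \emph{$R$-close} if each gap and each distance is either the same for both, or at least $R$ for both. We need two facts.

(a) If $\k(b)=\k(t^\l)$, then $d_o(\l,b)\in\BZ$ at the breaks of $b$, and $\len(\l,b)=\sum_o\lceil d_o(\l,b)\rceil$.

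This is the length formula of Chai, Kottwitz and Hamacher, see \cite{Ch}, \cite{Ko06} and \cite[\S3.3]{Ha}.

(b) Let $\k(b)=\k(b')$. If $d_o(\l,b')\ge d_o(\l,b)$ at all the breaks of $b'$, then this holds for all $o$.

Indeed, write $\nu_b-\nu_{b'}=\sum x_\a\a^\vee$ and let $J$ be the set of simple roots vanishing on $\nu_{b'}$. By assumption $x_\a\ge0$ outside $J$. So $\sum_{\a\in J}x_\a\a^\vee$ is nonnegative on $J$, and hence has nonnegative coefficients.

\subsection{Slopes}
Let $\phi$ be a $\s^m$-linear endomorphism of $\bF^d$, not necessarily bijective. Set $\slo(\phi)=\lim_j\val(\phi^j)/j$. This is $\infty$ if $\phi$ is nilpotent. Otherwise it is the least Newton slope of the bijective part of $\phi$, and lies in $\frac1{d!}\BZ$. The following estimates go back to Katz \cite{Ka} and Zink \cite{Zi}.

\begin{lemma}\label{slope}
Let $n\ge0$ and $\val\phi\ge-n$.

(1) If $\slo(\phi)\ge0$, then $\val(\phi^j)\ge-(d-1)n$ for all $j\ge0$.

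(2) For $s\in\BQ$ there is $j=j(s,n,d)$ such that $\slo(\phi)>s$ if and only if $\val(\phi^j)>js$.
\end{lemma}

\begin{proof}
(1) The iterates of $v\in\bO^d$ generate a bounded $\bO$-module $L$. The space $L/tL$ has dimension at most $d$, so it is spanned by $v,\dots,\phi^{d-1}v$. These vectors therefore generate $L$.

(2) One direction holds because $\val(\phi^j)$ is superadditive. For the other, let $s'$ be the least element of $\frac1{d!}\BZ$ greater than $s$, and apply (1) to $t^{-d!s'}\phi^{d!}$.
\end{proof}

So, in a bounded algebraic family, the conditions $\slo>s$ and $\slo\ge s$ are Zariski closed and depend only on $\phi$ modulo a fixed power of $t$. We refer to the latter property as the \emph{continuity} of $\slo$.

Fix $N_0\ge1$ with all $N_0\o_o\in\BZ\Phi$. Let $V_o$ be the Weyl module of lowest weight $-N_0\o_o$, defined over $F$ and extended to $\bF$. Let $\pr_J$ be the projection of $V_o$ onto the sum of the weight spaces with weights in $-N_0\o_o+\BZ J$. For $\g\in\bG\s$ with $\g t^\l\in[b]\s$, we have
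\begin{equation}\label{dist}
\slo\bigl(t^{N_0\<\l,\o_o\>}\g t^\l\mid V_o\bigr)=N_0\,d_o(\l,b).
\end{equation}
This slope has multiplicity one if $o$ is a break of $b$. Let $f_o(g)$ be the diagonal coefficient of $g\in\bG$ at the lowest weight vector, and set $v_o(g)=\val f_o(g)/N_0$.

\subsection{Affine Deligne-Lusztig varieties}
In mixed characteristic, all the schemes below are perfect schemes. A bounded subset $Y\subset\bG$ is \emph{admissible} if it is stable under some $\bK_m$ and $Y/\bK_m$ is constructible. We set $\dim Y=\dim Y/\bK_m-\dim\bK/\bK_m$. This is invariant under $\s$ and under left and right translations. A subgroup $H$ \emph{has level $n\ge1$} if it is admissible, $\s$-stable and contained in a parahoric subgroup, it contains $\bK_n$, and its elements have size at most $n$.

The intersection of $[b]$ with an admissible set is admissible (Proposition \ref{dim}). For an admissible subgroup $H$ and $\g\in\bG\s$, set
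$$\cd(H\g,b)=\codim_H\{h\in H;\ h\g\in[b]\s\}.$$
We use the same notation when $H$ is the intersection of an admissible subgroup with a unipotent subgroup of $\BG$. This number is unchanged when $H$ and $\g$ are conjugated simultaneously. For admissible $H'\subset H$, the theorem on fiber dimensions gives
\begin{equation}\label{fiber}
\cd(H\g,b)=\min_i\bigl(i+\codim_H\{h;\ \cd(H'h\g,b)=i\}\bigr).
\end{equation}

For $x\in\tW$, write $X_x(b)=X^{\breve I}_{\dot x}(b)$. We use the following results of He.

\begin{theorem}\label{he}
(1) $\dim X_x(b)\le\frac12\bigl(\ell(x)+\#\Phi^+-\df(b)\bigr)-\<\nu_b,\rho\>$.

(2) $\dim X_x(b)$ depends only on $x$, $\k(b)$, $\nu_b$ and the based root datum with its $\s$-action. It does not depend on $F$.
\end{theorem}

Part (1) is a weak form of the bound by the virtual dimension, \cite[Theorem 2.1]{He21}. Part (2) follows from the Deligne-Lusztig reduction, see \cite[Theorem 6.1]{He14} and \cite[\S3.1--3.2]{He21}.

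\section{Transversal slices}\label{slices}

\subsection{Definition}
Let $p$ be a point of the apartment $X_*\otimes\mathbb R$. The \emph{depth} of a root element $u_\a(x)$ is $\val x+\<p,\a\>$. Let $G_r$ and $G_{r+}$ be the Moy-Prasad subgroups of $\bG$ at $p$. We call $p$ \emph{regular} if it lies in the interior of an alcove.

Let $\theta\in N_T\s$, with image $\bar\theta\in W_0\s$. It acts on the apartment, where $t^\l$ acts as translation by $-\l$. Set $v=\theta\i p-p$. Conjugation by $\theta$ maps $U_\a$ to $U_{\bar\theta\a}$ and raises the depth by $\<v,\a\>$. We call $(\theta,p)$ \emph{balanced} if $\Phi_0=\{\a;\ \<v,\a\>=0\}$ is $\bar\theta$-stable. In this case, we set for $r>0$
$$\Psi=\{\a;\ \<v,\a\><0<\<v,\bar\theta\i\a\>\},\qquad S_r=\prod_{\a\in\Psi}(U_\a\cap G_r),\qquad E_r=G_r\cap\theta\i G_r\theta.$$
Then $S_r$ is a group, and $S_r\theta$ is our slice. Set $\partial(g)=g\theta g\i\theta\i$. The map $\partial:E_r\to G_r/G_{2r}$ is a homomorphism, as the target is abelian. The next argument is adapted from the proof of \cite[Theorem 2.1.2]{GHKR2}.

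\begin{lemma}\label{graded}
Let $(\theta,p)$ be balanced. Then $G_r/G_{r+}$ is generated by the images of $S_r$, $\partial(T\cap E_r)$ and the $\partial(U_\a\cap E_r)$. If $\Psi=\emptyset$, then $E_r$ acts transitively on $G_r\theta$ by conjugation.
\end{lemma}

\begin{proof}
On the part of $G_r/G_{r+}$ coming from $T$ and $\Phi_0$, the element $\theta$ acts by a $\s$-linear bijection. So $1-\theta$ is surjective there. Let $u\in U_\a$ have depth $r$. If $\<v,\a\>>0$, then $u\in E_r$ and $\partial(u)\equiv u$. If $\<v,\bar\theta\i\a\><0$, then $\theta\i u\theta\in E_r\cap G_{r+}$, and its image is $u\i$. The remaining roots are those in $\Psi$. The last statement follows by successive approximation.
\end{proof}

\subsection{Standard elements}\label{standard}
Given $b$, let $M_I$ be the centralizer of $\nu_b$. By \cite{Ko85}, $[b]$ comes from a basic class of $M_I$. So $[b]\s$ contains an element $\theta\in(N_T\cap M_I)\s$, with Newton point $\nu_b$, that stabilizes the base alcove of $M_I$. The affine map $\theta+\nu_b$ has finite order and fixes an interior point $p$ of this alcove. Adding a generic multiple of $\xi_I$, we make $p$ regular. Then $\theta\i p-p=\nu_b$ is fixed by $\bar\theta$. So $(\theta,p)$ is balanced and $\Psi=\emptyset$.

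The basic classes of $M_I$ are indexed by $\pi_1(M_I)_\s$, in which the image of $\Lambda_I^\s$ has finite index. So we may choose these representatives in the form $\theta=\theta_0t^\mu$, where $\mu\in\Lambda_I^\s$ and $(I,\theta_0,p)$ runs over a fixed finite set. We call them the \emph{standard elements}.

The following is a form of the finiteness theorem of Rapoport and Zink \cite{RZ}. Linear bounds of this kind appear in \cite{Ro} and \cite{CN}. We include a proof because we need uniformity in $b$.

\begin{proposition}\label{linear}
Let $n\ge1$. Every $\g\in\bG\s$ with $|\g|\le n$ is of the form $g\i\theta g$ with $\theta$ standard and $|g|=O(n)$. The implied constant depends only on $\BG$.
\end{proposition}

\begin{proof}
Write $\g=g\i\theta g$, with $\theta$, $I$, $b$ as above. The slopes of $\g$ are $O(n)$, so $\nu_b$ and $|\theta|$ are $O(n)$. By the Iwasawa decomposition, we may assume that $g=um$ with $u\in U_I$ and $m\in M_I$. The Levi component $m\i\theta m$ of $\g$ has size $O(n)$.

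Choose $s$, depending only on $\theta_0$, with $\theta^st^{-s\nu_b}\in T(\bO)\s^s$. Then $m\i\theta^st^{-s\nu_b}m$ has size $O(n)$ and slope zero. By Lemma \ref{slope} (1), all its powers have size $O(n)$. Hence, in the extended building of $M_I$, the orbit of $m\cdot0$ under the isometry $\theta+\nu_b$ has diameter $O(n)$. Its circumcenter is a fixed point. The fixed points form the extended building of $\mathbb J_b$ over $F$, which depends only on $\theta_0$, and on which $\mathbb J_b(F)$ acts cocompactly. After multiplying $g$ on the left by an element of $\mathbb J_b(F)$, we thus have $|m|=O(n)$.

Now $u_1=\partial(u\i)\in U_I$ has size $O(n)$. So it lies in $t^{-j\xi_I}(U_I\cap G_0)t^{j\xi_I}$ for some $j=O(n)$. This closed group consists of elements of size $O(n)$, and conjugation by $\theta$ maps it into itself. Since $\theta$ contracts $U_I$, it contains $u\i=u_1(\theta u_1\theta\i)(\theta^2u_1\theta^{-2})\cdots$.
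\end{proof}

For Iwahori subgroups, the next formula is \cite[Theorem 2.23]{He16}.

\begin{proposition}\label{dim}
If $Y$ is admissible, then so is $Y\cap[b]$. If $H$ has level $n$, then
$$\dim X^H_y(b)=\ell_H(y)-\<\nu_b,2\rho\>-\cd(Hy\s,b).$$
\end{proposition}

\begin{proof}
We may assume that $\theta=b\s$ is standard. Let $\Gamma=\{g;\ |g|\le C\}$ with $C$ large. By Lemma \ref{graded} and Proposition \ref{linear}, $(Y\cap[b])\s=Y\s\cap\bigcup_{g\in\Gamma}g\i G_r\theta g$ for any $r>0$. This is admissible by Chevalley's theorem.

Now let $Y=HyH$. Take $r$ so large that $G_r\subset\bK$ and $g\i G_rg\subset H$ for all $g\in\Gamma$. Consider
$$\{(g,z)\in\Gamma\times Y\s;\ gzg\i\in G_r\theta\}.$$
Its first projection has image $\tilde X=\{g\in\Gamma;\ g\i\theta g\in Y\s\}$, and the fibers have dimension $\dim G_r$. Its second projection has image $(Y\cap[b])\s$. By Lemma \ref{graded}, the fibers have the form $\Gamma\cap E_r\mathbb J_b(F)g_0$, so they are finite unions of cosets of $E_r$. Conjugation by $\theta\i$ maps $U_I^-\cap G_r$ into itself, with image of codimension $\dim G_r/E_r$. Passing to $\theta^{-s}$, we see that this number is $\<\nu_b,2\rho\>$. Hence $\dim\tilde X=\dim(Y\cap[b])-\<\nu_b,2\rho\>$ for all large $C$.

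Finally, $(h,h')\mapsto h'hy\s(h')\i$ maps $H\times H$ onto $Y$ with fibers of constant dimension. So $Y\cap[b]$ has codimension $\cd(Hy\s,b)$ in $Y$.
\end{proof}

\subsection{From balls to slices}
In this subsection, $(\theta,p)$ is any balanced pair.

\begin{proposition}\label{slice}
For $r>0$ we have $\cd(G_r\theta,b)=\cd(S_r\theta,b)$.
\end{proposition}

\begin{proof}
For $s\ge r$, the group $G_{s+}S_r$ is normal in $G_sS_r$. By Lemma \ref{graded}, $E_s$ permutes the cosets of $G_{s+}S_r$ in $G_sS_r\theta$ transitively. By \eqref{fiber}, $\cd(G_sS_r\theta,b)$ is thus independent of $s$. For large $s$ it equals $\cd(S_r\theta,b)$, by admissibility.
\end{proof}

Let $D$ be the closed subgroup of $G_r/G_{2r}$ generated by $\partial(T\cap E_r)$ and the $\partial(U_\a\cap E_r)$. Let $Q=(G_r/G_{2r})/D$.

\begin{proposition}\label{squeeze}
Suppose that $\cd(S_r\theta,b)=\cd(S_{2r}\theta,b)+\dim S_r/S_{2r}<\infty$. Let $H$ be an admissible subgroup with $G_{2r}\subset H\subset G_r$, and let $Q_H$ be its image in $Q$. Then
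$$\cd(H\theta,b)=\cd(S_{2r}\theta,b)+\dim Q_H.$$
\end{proposition}

\begin{proof}
Conjugation by $g\in E_r$ takes $G_{2r}h\theta$ to $G_{2r}h\,\partial(g)\theta$. So $h\mapsto\cd(G_{2r}h\theta,b)$ is a function on $Q$. By \eqref{fiber},
$$\cd(G_r\theta,b)-\dim Q\ \le\ \cd(H\theta,b)-\dim Q_H\ \le\ \cd(G_{2r}\theta,b).$$
By Lemma \ref{graded} for the depths in $[r,2r)$, the map $S_r/S_{2r}\to Q$ is surjective. By Proposition \ref{slice} and the assumption, the left term is therefore at least the right term.
\end{proof}

\section{The model slices}\label{models}

\subsection{Definition}
A \emph{model} is a quadruple $(J,\d,\theta_0,p)$, where $J\subset\D$, $\d\in W_0\s$, $\theta_0\in N_T\s$ and $p$ is a regular point, such that
\begin{itemize}
\item $\d(J)=J$ and $\bar\theta_0\in W_J\d$;
\item the function $\a\mapsto\<\theta_0\i p-p,\a\>$ on $\Phi_J$ is $\bar\theta_0$-invariant.
\end{itemize}
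We say that $\l$ is \emph{$N$-large} if $\l\in\Lambda_J$ and $\<\l,\a\>\ge N$ for $\a\in\D\setminus J$. Set $\theta_\l=\theta_0t^\l$. Then $\theta_\l\i p-p=\theta_0\i p-p+\l$. If $N$ is large enough and $\l$ is $N$-large, then $(\theta_\l,p)$ is balanced and $\Psi=\Phi^-\cap\d\Phi^+$. In particular, the groups $S_r$ do not depend on $\l$. Let $S=S_r$ for small $r>0$, and let
$$\Sigma=\{o;\ \d\o_o\ne\o_o\}.$$

\begin{theorem}\label{model}
For each model there are numbers $N$, $e$ and $d_o^0$ $(o\notin\Sigma)$ such that the following holds for all $N$-large $\l$ and all $b$ with $\k(b)=\k(\theta_\l)$.

(1) If $S\theta_\l$ meets $[b]\s$, then $d_o(\l,b)=d_o^0$ for $o\notin\Sigma$ and $d_o(\l,b)\ge-N$ for $o\in\Sigma$.

(2) If $d_o(\l,b)=d_o^0$ for $o\notin\Sigma$ and $d_o(\l,b)\ge N$ for $o\in\Sigma$, then
$$\cd(S\theta_\l,b)=\len(\l,b)+e.$$
\end{theorem}

\subsection{Purity}
In this subsection $\bF=k((t))$. Viehmann \cite[Theorem 1]{Vi13} proved the following. Let $Z$ be an integral noetherian $k$-scheme with a map to the loop group of $GL_d$, and fix a break point of the generic Newton polygon. Then the open subscheme where the Newton polygon passes through this point is affine over $Z$. We need a variant for maps that may degenerate.

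\begin{lemma}\label{purity}
Let $Z$ be an irreducible affine $k$-variety and $\phi=A\s$, where $A$ is a $d\times d$ matrix over $k[Z]((t))$. Suppose that at a general point, $\phi$ is bijective and its least slope $s$ has multiplicity one. Then $\{z;\ \slo(\phi_z)>s\}$ is empty or of pure codimension one.
\end{lemma}

\begin{proof}
The matrix $\left(\begin{smallmatrix}A&t^m\\t^m&0\end{smallmatrix}\right)$ is invertible. For large $m$, by continuity, it defines the same loci $\slo\ge s$, $\slo>s$ and $\slo(\wedge^2)>2s$ as $A$. So the complement of our locus is affine, by Viehmann's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{model}}
The group $G_0$ is an Iwahori subgroup. By Lang's theorem, $T(\bO)$ permutes the cosets of $G_{0+}$ in $G_0\theta_\l$ transitively. So $\cd(S\theta_\l,b)=\cd(G_0\theta_\l,b)$ by Proposition \ref{slice}. A fixed element of $N_T$ conjugates $G_0\theta_\l$ to $\breve I\dot x\s$, where $x\in\tW$ and $\ell(x)-\<\l,2\rho\>$ is bounded. By Proposition \ref{dim},
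$$\cd(S\theta_\l,b)=\ell(x)-\<\nu_b,2\rho\>-\dim X_x(b).$$
By Theorem \ref{he} (1), we deduce that

(a) $\cd(S\theta_\l,b)-\len(\l,b)$ is bounded below.

The statement to be proved is unchanged on passing to the adjoint group. By Theorem \ref{he} (2), it does not depend on $F$. So we assume that $\BG$ is adjoint, that $F=\mathbb F_q((t))$, and that $q$ exceeds the height of every root. We take $\xi_J=\sum_{\a\notin J}\o_\a^\vee$.

\smallskip\noindent\emph{The family.}
For $a\in\bO^{\D\setminus J}$, let $\iota(a)$ act on the weight $-N_0\o_o+\sum n_\a\a$ of $V_o$ by $\prod_{\a\notin J}a_\a^{n_\a}$. For $u\in S$, set $\phi_o(u,a)=u\theta_0\iota(a)$. This is a bounded family. If all the $a_\a$ are nonzero, let $\l=\sum\val(a_\a)\o_\a^\vee$, and let $[b]\s$ be the class of
$$\g(u,a)=u\theta_0\prod_{\a\notin J}\o_\a^\vee(a_\a).$$
We call $(\l,b)$ the \emph{type} of $(u,a)$. As in \eqref{dist}, $\slo\phi_o(u,a)=N_0d_o(\l,b)$. This gives the lower bound in (1).

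At the origin, $\phi_o(1,0)=\theta_0\pr_J$. If $o\in\Sigma$, then its square is zero by Lemma \ref{comb} (1). If $o\notin\Sigma$, then $\theta_0$ preserves the image of $\pr_J$, so the slope is finite. We denote it by $N_0d^0_o$. By continuity, the slope keeps this value on a $t$-adic neighborhood of $(1,0)$. For $\xi=j\xi_J$, we have
$$t^{-\xi}S\theta_\l t^\xi=(t^{-\xi}St^\xi)\,\theta_{\l+\xi-\d\i\xi},\qquad\<\xi-\d\i\xi,\o_o\>=0\quad(o\notin\Sigma).$$
Fix $j$ so large that $t^{-\xi}St^\xi$ is close enough to $1$. We see that (1) holds with some $N=N_1$.

\smallskip\noindent\emph{The cone.}
Let $\CA=S\times(t^{N_1}\bO)^{\D\setminus J}$. The $t$-adic digits of the root coordinates and of the $a_\a$ make it an affine space over $k$, in general of infinite dimension. A \emph{cylinder} is a subset defined by a constructible condition on finitely many digits. The points of type $(\l,b)$ form a cylinder $\CA_{\l,b}$.

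Fix $\mu_0\in X_*$ with $\k(t^{\mu_0})=\k(\theta_0)$. Set
$$m_o(\l,b)=\lceil d_o(\l+\mu_0,b)\rceil,\qquad e(\l,b)=\cd(S\theta_\l,b)-\sum_om_o(\l,b).$$
By \S\ref{BG} (a), $\sum_om_o(\l,b)=\len(\l,b)+\<\mu_0,\rho\>$. So by (a), the integer $e(\l,b)$ attains a minimum on the types that occur in $\CA$. We call a type \emph{optimal} if it attains this minimum. We must show that the pairs in (2) are optimal.

By Lang's theorem for the $\bO$-points of the center of $M_J$, the set $\g(S,a)$ is conjugate to $S\theta_\l$ by an element normalizing $S$. Hence
\begin{equation}\label{codim}
\codim\CA_{\l,b}=\sum_{\a\notin J}(\<\l,\a\>-N_1)+\sum_om_o(\l,b)+e(\l,b).
\end{equation}

For $z\in k^\times$, conjugation of $\g(u,a)$ by $\xi_J(z)^{-q}$ multiplies the coordinate of $u$ at $\beta\in\Psi$ by $z^{-q\<\xi_J,\beta\>}$, and it multiplies $a_\a$ by $z^{q-\<\xi_J,\d\a\>}$. All these exponents are positive by our choice of $q$; compare \cite[\S9]{DL}. This action preserves types. Therefore

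(b) the closure of each irreducible component of $\CA_{\l,b}$ contains the origin $(1,0)$.

\smallskip\noindent\emph{One step.}
Call the integers $\<\l,\a\>$ $(\a\notin J)$ and $m_o(\l,b)$ the \emph{coordinates} of a type. We claim that

(c) if $(\l,b)$ is optimal, and we select either some $\a\in\D\setminus J$ or a break $o\in\Sigma$ of $b$, then there is an optimal type in which the selected coordinate is larger by one and the others are unchanged.

Let $Z$ be the closure of a component of $\CA_{\l,b}$ of least codimension. Consider the closed cylinder in $Z$ where $\val a_\a$, respectively $\slo\phi_o$, exceeds its generic value. It contains the origin by (b). In the first case, it is the zero set of one digit. In the second case, we apply Lemma \ref{purity} after setting all sufficiently high digits equal to zero. In both cases it has a component $Z'$ of codimension one in $Z$.

No $a_\a$ vanishes identically on a nonempty cylinder, and only finitely many $b$ occur for a given $\l$. So a dense open part of $Z'$ has a single type $(\l',b')$. By semicontinuity, no coordinate decreases. The selected one increases; in the second case this is because $d_o(\l+\mu_0,b)$ is an integer. We also have $e(\l',b')\ge e(\l,b)$ and $\codim\CA_{\l',b'}\le\codim\CA_{\l,b}+1$. Now (c) follows from \eqref{codim}.

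\smallskip\noindent\emph{Conclusion.}
Fix an optimal type, and let $N\ge N_1$ exceed its gaps and distances. Let $(\l,b)$ be as in (2). Applying (c) to the roots $\a$, we find an optimal type $(\l,b')$ with $m_o(\l,b')\le m_o(\l,b)$ for all $o$. Choose one with $\sum_om_o(\l,b')$ maximal.

At the breaks of $b$, the number $d_o(\l+\mu_0,b)$ is an integer, and so $d_o(\l,b)\ge d_o(\l,b')$. By \S\ref{BG} (b), this holds for all $o$. Suppose that $[b']\ne[b]$. By \S\ref{BG} (b) again, the inequality is strict at some break $o$ of $b'$. Then $m_o(\l,b')<m_o(\l,b)$, and $o\in\Sigma$ by (1). So (c) contradicts the maximality. Hence $(\l,b)$ is optimal. \qed

\section{From a ball to a model slice}\label{reduction}

This section is devoted to the following result.

\begin{theorem}\label{ball}
There is a constant $c$, depending only on $\BG$, with the following property. Let $n\ge1$ and $\g\in\bG\s$ with $|\g|\le n$. Let $(\l,b)$ and $(\l',b')$ be $cn$-close, with $\k(b)=\k(\g t^\l)$ and $\k(b')=\k(\g t^{\l'})$. Then
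$$\cd(\bK_n\g t^\l,b)-\len(\l,b)=\cd(\bK_n\g t^{\l'},b')-\len(\l',b').$$
\end{theorem}

\subsection{A normal form}
Let $\BK$ be a field containing $\bF$, with an automorphism extending $\s$. In this subsection, groups stand for their $\BK$-points. For $\d=w\s\in W_0\s$, let $\dot\d=\dot w\s$, where $\dot w\in\bK$ is the Tits representative. We call \emph{$J$-equivalence} the equivalence relation on $\BG(\BK)\s$ generated by
$$\g\sim u\g u'\quad(u\in U_J,\ u'\in U_J^-),\qquad\g\sim l\g l\i\quad(l\in M_J).$$
The next result is B\'edard's induction, as used in \cite{Lu} and \cite{PWZ}. We check that it works for an abstract automorphism.

\begin{proposition}\label{normal}
Every $\g\in\BG(\BK)\s$ is $J$-equivalent to an element of $M_{J'}\dot\d$, where $\d(J)\subset\Phi^+$ and $J'$ is as in Lemma \ref{comb} (2).
\end{proposition}

\begin{proof}
Consider the pairs $(I,\d)$ with $I\subset J$ such that $\d$ is minimal in $W_I\d W_J$, the set $I_1=J\cap\d\i(I)$ is contained in $I$, and $\g$ is equivalent to an element of $P_I\dot\d$. By the Bruhat decomposition, there is one with $I=J$.

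Given such a pair, minimality gives $\Phi_J\cap\d\i\Phi_I=\Phi_{I_1}$. So $P'=M_I\cap P^-_{\d(I_1)}$ satisfies $\dot\d\i P'\dot\d\subset M_{I_1}U_J^-$. We have $P_I=\bigcup_xP_{I_1}\dot xP'$, where $x\in W_I$ is minimal in $W_{I_1}xW_{\d(I_1)}$. Hence $\g$ is equivalent to an element of some $P_{I_1}\dot x\dot\d$. The element $x\d$ maps $J$ to positive roots, and its inverse maps $I_1$ to positive roots in $\d\i\Phi_I$. So $(I_1,x\d)$ is again such a pair.

We may thus assume that $I_1=I$. Then $\d(I)=I$, so $I\subset J'$. Hence $\g\sim g\dot\d$ with $g\in P_{J'}\cap M_J$. Let $\psi(g)$ be the $M_J$-component of $\dot\d g\dot\d\i\in P_{J'}$. Then $g\dot\d\sim\dot\d g\sim\psi(g)\dot\d$. The endomorphism $\psi$ of $P_{J'}\cap M_J$ preserves $M_{J'}$. A power of it kills $U_{J'}\cap M_J$, because $\Phi_{J'}=\bigcap_j\d^j\Phi_J$.
\end{proof}

\subsection{Proof of Theorem \ref{ball}}
Suppose that the theorem is false. For each $i\ge1$, choose a counterexample $(n,\g,\l,b,\l',b')$ for $c=i$. Call a coset of $\bK_R$ in $\bK_n\g$ \emph{bad} if the equality of the theorem fails with this coset in place of $\bK_n\g$. By \eqref{fiber}, each bad coset of $\bK_R$ contains a bad coset of $\bK_{R+1}$. Since $\bF$ is complete, we may change $\g$ so that

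(a) $\bK_R\g$ is bad for all $R\ge n$.

Fix a nonprincipal ultrafilter on the indices $i$. From now on all the data are sequences, and each assertion holds for $i$ in a member of the ultrafilter. A \emph{constant} is independent of $i$. We write $x=O(n)$ if $|x|\le Cn$ for some constant $C$, and $x\gg n$ if $x\ge Cn$ for every constant $C$. A sequence in $\bG$ is \emph{negligible} if it lies in $\bK_R$ for some $R\gg n$.

Let $J=\{\a\in\D;\ \<\l,\a\>=O(n)\}$. Since the two pairs are $in$-close,

(b) $\l-\l'\in\Lambda_J$, the gaps of $\l$ and $\l'$ outside $J$ are $\gg n$, and for each $o$ the distances $d_o(\l,b)$ and $d_o(\l',b')$ are either equal or both $\gg n$.

Property (b) and the number $\len(\l,b)-\len(\l',b')$ are unchanged if the same coweight of norm $O(n)$ is added to $\l$ and $\l'$. Moving a factor of size $O(n)$ from $t^\l$ and $t^{\l'}$ into $\g$, we may assume that $\l,\l'\in\Lambda_J$ and $|\g|=O(n)$.

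\smallskip\noindent\emph{Step 1: the normal form.}
In the ultrapower of $\bF$, the sequences with valuation at least $-Cn$ for some constant $C$ form a valuation ring. Let $\BK$ be its residue field. The sequences of size $O(n)$ in $\bG$ map to $\BG(\BK)$, and the kernel consists of the negligible ones. The elements of $T(\BK)$ and of the root subgroups lift, so the elements of the standard Levi subgroups and of their unipotent radicals lift. By Proposition \ref{normal}, there are a constant $\d$ with $\d(J)\subset\Phi^+$, and elements $u\in U_J$, $u'\in U_J^-$, $l\in M_J$, $m\in M_{J'}$ of size $O(n)$, such that
$$(ul)\i\g\,lu'=(\text{negligible})\cdot m\dot\d.$$
The elements $\epsilon=t^{-\l}u't^\l$ and $t^\l ut^{-\l}$ are negligible, and $t^\l ul\epsilon=(t^\l ut^{-\l})\,lu'\,t^\l$. So
\begin{equation}\label{approx}
(ul\epsilon)\i\,\g t^\l\,(ul\epsilon)=(\text{negligible})\cdot m\dot\d t^\l.
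\end{equation}
The same holds for $\l'$, with the same $u$, $l$ and $m$.

\smallskip\noindent\emph{Step 2: the model.}
Conjugation by $\dot\d$ is the Frobenius of a reductive $\mathcal O_F$-form of $M_{J'}$. Apply Proposition \ref{linear} to this group. After changing $l$ and $u'$, we may assume that $m\dot\d=\theta_1t^\mu$ is a standard element of it. Here $(I,\theta_1,p)$ is constant, with $I\subset J'$, and $\mu\in\Lambda_I$ is $\d$-invariant of norm $O(n)$.

For $\a\in J'$, the number $\<\mu,\a\>$ is bounded below. So it is constant or tends to infinity. Let $J''\supset I$ be the $\d$-stable set of those $\a\in J'$ for which it is constant. Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is one suitable term of the sequence $\mu$ and $\mu_2\in\Lambda_{J''}$. Set $\theta_0=\theta_1t^{\mu_1}$. Move $p$ by a vector orthogonal to $J'$ to make it regular for $\BG$. Then $(J'',\d,\theta_0,p)$ is a model, independent of $i$. We use the notation of Theorem \ref{model} for it.

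Let $\zeta$ be as in Lemma \ref{comb} (2), for $J$ and $\d$. For $\chi\in\Lambda_{J''}$ and $j\ge0$, set
$$\chi_j=\chi+j(\d\i\zeta-\zeta),\qquad S^{(j)}=t^{-j\zeta}St^{j\zeta}.$$
Then
\begin{equation}\label{scale}
t^{j\zeta}\theta_\chi t^{-j\zeta}=\theta_{\chi_j},\qquad\cd(S^{(j)}\theta_\chi,b)=\cd(S\theta_{\chi_j},b).
\end{equation}
Put $\chi=(\l+\mu_2)_{Cn}$ and $\chi'=(\l'+\mu_2)_{Cn}$ for a large integer constant $C$. For any $j\ge0$ with $j=O(n)$, the coweights $\chi_j$ and $\chi'_j$ are $N$-large. Indeed, their gaps are $\gg n$ outside $J$, at least $N$ on $J\setminus J'$ by the choice of $C$, unbounded on $J'\setminus J''$, and zero on $J''$.

Let $g=ul\,t^{-Cn\zeta}$, which has size $O(n)$. For a large integer constant $A$, set
$$r=2An,\qquad R=3An,\qquad H=g\i\bK_Rg.$$
Then $G_{2r}\subset H\subset G_r$, and $H$ contains the negligible elements. By \eqref{approx} and \eqref{scale}, the cosets $\bK_R\g t^\l$ and $\bK_R\g t^{\l'}$ are conjugate to $H\theta_\chi$ and $H\theta_{\chi'}$. To contradict (a), it suffices to show that for some such $A$,
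\begin{equation}\label{goal}
\cd(H\theta_\chi,b)-\len(\chi,b)=\cd(H\theta_{\chi'},b')-\len(\chi',b').
\end{equation}

\smallskip\noindent\emph{Step 3: the comparison.}
The coweight $\zeta$ is negative on $\Psi=\Phi^-\cap\d\Phi^+$. So there is a constant $\eta>0$, independent of $A$, such that
$$S^{(2r)}\subset S_{2r}\subset S_r\subset S^{(\lfloor\eta r\rfloor)}\subset S.$$
Since the sum of the roots in $\Psi$ is $\d\rho-\rho$, we have
$$d_o(\chi_j,b)=d_o(\chi,b)-j\<\zeta,\o_o-\d\o_o\>,\qquad\len(\chi_j,b)=\len(\chi,b)-\dim S/S^{(j)}.$$
The number $\<\zeta,\o_o-\d\o_o\>$ is zero for $o\notin\Sigma$. It is positive for $o\in\Sigma$, by Lemma \ref{comb} (1) applied to $J'$.

Consider the condition that $d_o(\chi,b)=d_o^0$ for $o\notin\Sigma$ and $d_o(\chi,b)\gg n$ for $o\in\Sigma$. By (b), it holds for $(\chi,b)$ if and only if it holds for $(\chi',b')$.

Suppose first that it fails. For large $A$ and $j=\lfloor\eta r\rfloor$, Theorem \ref{model} (1) shows that $S\theta_{\chi_j}$ does not meet $[b]\s$. By \eqref{scale} and Proposition \ref{slice}, neither does $G_r\theta_\chi$. The same applies to $(\chi',b')$. So both sides of \eqref{goal} are infinite.

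Suppose now that it holds. By Theorem \ref{model} (2) and \eqref{scale}, the identity
$$\cd(S'\theta_\chi,b)+\dim S/S'=\len(\chi,b)+e$$
holds for $S'=S$ and for $S'=S^{(2r)}$. The left side is the codimension in $S$ of $\{x\in S';\ x\theta_\chi\in[b]\s\}$, which is monotone in $S'$. So the identity also holds for $S_r$ and $S_{2r}$. By Proposition \ref{squeeze},
$$\cd(H\theta_\chi,b)-\len(\chi,b)=e-\dim S/S_{2r}+\dim Q_H,$$
and similarly for $(\chi',b')$.

It remains to see that the subgroup $D\subset G_r/G_{2r}$ is the same for $\theta_\chi$ and $\theta_{\chi'}$. As $\chi-\chi'\in\Lambda_J$, these two elements act in the same way on $T$ and on $U_\a$ for $\a\in\Phi_J$. On the other root subgroups, both change the depth by an amount $\gg n$ in absolute value. So in both cases, $\partial(U_\a\cap E_r)$ has the same image as $U_\a\cap G_r$ if $\a\in\Phi^+\setminus\Phi_J$, and the same image as $U_{\bar\theta_0\a}\cap G_r$ if $\a\in\Phi^-\setminus\Phi_J$. This proves \eqref{goal}. \qed

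\section{Proof of main theorem}

We define $d^H_y(b)$ by \eqref{expected}.

\begin{theorem}\label{main}
Let $\BG$ be a connected reductive group over $\mathcal O_F$. There are constants $c\le c'$ with the following properties. Let $H$ have level $n$. Let $y=k_1t^\l k_2$ with $k_1,k_2\in\bK$ and $\l$ dominant, and let $\k(b)=\k(y)$.

(1) Let $y'=k_1t^{\l'}k_2$ and $\k(b')=\k(y')$. If $(\l,b)$ and $(\l',b')$ are $cn$-close, then $X^H_y(b)\ne\emptyset$ if and only if $X^H_{y'}(b')\ne\emptyset$, and
$$\dim X^H_y(b)-d^H_y(b)=\dim X^H_{y'}(b')-d^H_{y'}(b').$$

(2) Suppose that all the gaps of $\l$ are at least $c'n$. Set
$$Z=\{h\in H;\ v_o(\s\i(k_2)hk_1)=\lceil d_o(\l,b)\rceil\text{ for all }o\}.$$
Then $X^H_y(b)\neq\emptyset$ if and only if $Z\ne\emptyset$, and
$$\dim X^H_y(b)=\ell_H(y)-\<\nu_b,2\rho\>-\codim_HZ.$$

(3) Suppose that all the distances $d_o(\l,b)$ are at least $c'n$. Let $J=\{\a\in\D;\ \<\l,\a\><cn\}$. Then $X^H_y(b)\ne\emptyset$ if and only if there is $h\in H$ such that $hk_1t^\l\pr_Jk_2\s$ is nilpotent on every $V_o$.
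\end{theorem}

If $\k(b)\neq\k(y)$, then $X^H_y(b)$ is empty. The condition in (3) is translated into the Weyl group in \S\ref{support}.

\subsection{Dependence on the gaps and distances}
Let $Y=k_2\s Hk_1$. It is a coset of $k_2Hk_2\i$, and a union of cosets $\bK_n\g$ with $|\g|\le n$. The elements $hy\s$ and $k_2\s hk_1t^\l$ are conjugate. So by Proposition \ref{dim},
$$\dim X^H_y(b)-d^H_y(b)=\len(\l,b)-\cd(Yt^\l,b).$$
Part (1) now follows from Theorem \ref{ball} and \eqref{fiber}.

\subsection{Dimension formula}
We prove (2). Set $m_o=\lceil d_o(\l,b)\rceil$. There is a constant $C$ such that the elements of size at most $n$ have valuation at least $-N_0Cn$ on each $V_o$. If some $m_o<-Cn$, then $Z$ is empty, and so is $X^H_y(b)$ by \eqref{dist}. So assume that all $m_o\ge-Cn$.

The $\s$-average of $\l$ minus $\nu_b$ is $\sum_o\frac{d_o(\l,b)}{\#o}\sum_{\a\in o}\a^\vee$. Hence, if $c'$ is large enough, each $o$ with $d_o(\l,b)<cn$ is a break of $b$. For such $o$ we have $d_o(\l,b)=m_o$.

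Choose $\a_o\in o$ for each $o$. Set $\l'=\l+j\xi_\emptyset$ and $b'=t^{\l'-\sum m_o\a_o^\vee}$ with $j$ large. Then $d_o(\l',b')=m_o$. So $(\l',b')$ is $cn$-close to $(\l,b)$, and $\len(\l',b')=\sum m_o=\len(\l,b)$. By (1), $\cd(Yt^\l,b)=\cd(Yt^{\l'},b')$.

Let $\g=\s g\in Y$, where $g=\s\i(k_2)hk_1$. As $j\to\infty$, the operator $t^{N_0\<\l',\o_o\>}\g t^{\l'}$ on $V_o$ tends to $\g\pr_\emptyset$, uniformly in $h$. The limit has rank one and slope $\val f_o(g)$. By continuity and \eqref{dist}, for large $j$ we have $\g t^{\l'}\in[b']\s$ if and only if $h\in Z$. So $\cd(Yt^\l,b)=\codim_HZ$, and (2) follows from Proposition \ref{dim}.

\subsection{The nonemptiness pattern}
We prove (3). Set $\l_j=\l+j\xi_J$. For $\g\in Y$, the operator $t^{N_0\<\l_j,\o_o\>}\g t^{\l_j}$ tends to a fixed scalar multiple of $\g t^\l\pr_J$, uniformly in $\g$. The condition in (3) says that for some $\g\in Y$, this limit is nilpotent for all $o$.

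Suppose that the condition holds, and let $[b_j]\s$ be the class of $\g t^{\l_j}$. By continuity, all the distances of $(\l_j,b_j)$ tend to infinity. So this pair is $cn$-close to $(\l,b)$ for large $j$, and $X^H_y(b)\ne\emptyset$ by (1).

Conversely, suppose that $X^H_y(b)\ne\emptyset$. The weight $\o_o$ is a nonnegative combination of simple roots, and $\<\l,\o_o\>\ge d_o(\l,b)\ge c'n$. If $c'$ is large enough, it follows that $\o_o\notin\BQ J$, so $\<\xi_J,\o_o\>>0$. Let $b_j$ now be basic with $\k(b_j)=\k(t^{\l_j})$. Then all the distances of $(\l_j,b_j)$ tend to infinity.

We construct nested cosets $\bK_R\g_R\subset Y$, for $R\ge n$, such that $\bK_R\g_Rt^{\l_j}$ meets $[b_j]\s$ for all large $j$. For $R=n$, take $\g_n$ with $\g_nt^\l\in[b]\s$ and use Theorem \ref{ball}. Given $\g_R$, take a large $j\ge R$ such that $(\l_j,b_j)$ is $c(R+1)$-close to all the later pairs. Choose $\g_{R+1}\in\bK_R\g_R$ with $\g_{R+1}t^{\l_j}\in[b_j]\s$, and use Theorem \ref{ball} again. The $\g_R$ converge to some $\g\in Y$. By continuity and \eqref{dist}, $\g t^\l\pr_J$ has infinite slope on every $V_o$. This completes the proof of Theorem \ref{main}. \qed

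\subsection{Comparison with the basic class}

\begin{corollary}\label{ghkr}
Suppose that the adjoint group of $\BG$ is $F$-simple. There is a constant $C$ with the following property. Let $H$ have level $n$, let $b\in\bG$, and let $b_0$ be basic with $\k(b_0)=\k(b)$. Let $y\in\bK t^\l\bK$ with $\l$ dominant and $\<\l,2\rho\>\ge C(n+\<\nu_b,2\rho\>)$. Then $X^H_y(b)\ne\emptyset$ if and only if $X^H_y(b_0)\ne\emptyset$, and
$$\dim X^H_y(b)=\dim X^H_y(b_0)-\tfrac12\bigl(\<\nu_b,2\rho\>+\df(b)-\df(b_0)\bigr).$$
\end{corollary}

\begin{proof}
Each $\o_o$ is a strictly positive combination of all the simple roots. So for large $C$, all the distances of $(\l,b)$ and of $(\l,b_0)$ are at least $cn$. Apply Theorem \ref{main} (1).
\end{proof}

\subsection{Some remarks on the nilpotency condition}\label{support}
The condition in Theorem \ref{main} (3) is a full support condition. The following is the $\s$-linear analogue of the description of the boundary of a Steinberg fiber in \cite{HT}.

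\begin{proposition}
Let $\g\in\bG\s$, and let $\d=w\s$ be given by Proposition \ref{normal} with $\BK=\bF$. Then $\g\pr_J$ is nilpotent on $V_o$ if and only if the support of $w$ meets $o$.
\end{proposition}

\begin{proof}
We have $\pr_Ju=\pr_J=u'\pr_J$ for $u\in U_J$ and $u'\in U_J^-$, and $M_J$ commutes with $\pr_J$. So we may assume that $\g\in M_{J'}\dot\d$. Grade $V_o$ by the weights modulo $\BZ J'$. Then $\g$ permutes the graded pieces bijectively, according to $\d$. Hence $\g\pr_J$ fails to be nilpotent exactly when some weight $\chi$ has all its translates $\d^j\chi$ in $-N_0\o_o+\BZ J$.

If $\d\o_o=\o_o$, then the lowest weight has this property. Conversely, suppose that $\chi$ has it. Then $\chi$ and $\d\chi$ minimize each $\d^{-j}\xi_J$ on the set of weights. So they minimize the coweight $\zeta$ constructed in Lemma \ref{comb}, and both lie in $-N_0\o_o+\BZ J'$. By Lemma \ref{comb} (1), $\d\o_o=\o_o$. Finally, $w\o_o=\o_o$ if and only if the support of $w$ does not meet $o$.
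\end{proof}

For instance, suppose that $\k(b)=\k(y)$ and that all the gaps and distances are at least $c'n$. Then $X^H_y(b)\ne\emptyset$ if and only if $\s\i(k_2)Hk_1$ meets $B(\bF)\dot wB^-(\bF)$ for some $w\in W_0$ of full $\s$-support. This is the counterpart, at every level, of the support condition in \cite[Theorem 6.1]{He21}.

\subsection{An example}\label{example}
Let $\BG=GL_3$, $H=\bK_n$ and $0\le j<n$. Let $y=\dot w_0u_{12}(t^j)t^\l$, where $w_0$ is the longest element and the gaps of $\l$ are at least $c'n$. Modulo $B^-(\bO)$, the coset $\bK_n\dot w_0u_{12}(t^j)$ consists of the elements $\dot w_0x$ with $x\in U(\bO)$ and $(x_{12},x_{23},x_{13})\equiv(t^j,0,0)$ modulo $t^n$. Up to sign, the two principal minors are $x_{13}$ and $x_{13}-x_{12}x_{23}$. They range over the pairs in $(t^n\bO)^2$ that are congruent modulo $t^{n+j}$.

Let $\k(b)=\k(y)$, and let $m_1,m_2$ be the two distances rounded up. By Theorem \ref{main} (2),
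$$\dim X^H_y(b)=\begin{cases}3m_1+n,&\text{if }n\le m_1=m_2<n+j;\\ \<\l-\nu_b,\rho\>-\frac12\df(b)+2n+j,&\text{if }m_1,m_2\ge n+j,\end{cases}$$
and $X^H_y(b)$ is empty otherwise. Taking $j=n-1$, we see that the bound $cn$ in Theorem \ref{main} (1) cannot be replaced by an integer smaller than $2n-1$.

\subsection{A side remark}
Our proof gives no value for $c$. So the explicit range $\l\ge\nu_b+2\rho^\vee$ of \cite{He21}, for the shrunken Weyl chambers at the Iwahori level, is not a consequence of Theorem \ref{main}. We have also treated only unramified groups.

\end{document}
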